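\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\d}{\mathrm{d}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Optimal Sobolev Regularity for Integro-Differential Equations of Hamilton-Jacobi-Bellman Type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the Sobolev regularity of viscosity solutions of uniformly elliptic integro-differential equations of Hamilton-Jacobi-Bellman type with smooth kernels of order $\sigma\in(0,2)$. In every dimension and for every $p\in[1,\infty]$, all solutions of all such equations belong to $W^{s,p}_{\rm loc}$ if and only if $s\le\sigma_*+(2-\sigma_*)/p$, where $\sigma_*=\max\{1,\sigma\}$. The Hessian of a solution, so far known to be a measure, is shown to be a function with a fractional derivative in $L^1$. Above the threshold, a solution can fail to be in $W^{s,p}$ on every ball. For $\gamma>\sigma>1$ we also construct, in high dimension, a solution which is not $C^\gamma$ although all the operators generate symmetric stable processes.
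\end{abstract}

\section{Introduction}

This paper concerns the amount of smoothness that a controlled jump process forces on its value function. We consider the equation of Hamilton-Jacobi-Bellman (HJB) type
\begin{equation}\label{hjb}
\inf_{u\in U}\{L_{K_u}V(x)+f_u(x)\}=0,\qquad x\in B_1\subset\R^d,
\end{equation}
where $U$ is an arbitrary set of controls and
\[
L_K\ph(x)=\int_{\R^d}\delta_z\ph(x)K(z)\,\d z,\qquad \delta_z\ph(x)=\ph(x+z)+\ph(x-z)-2\ph(x).
\]
The kernels $K_u$ are even, smooth away from the origin and comparable to $|z|^{-d-\sigma}$, with $0<\sigma<2$. Put
\[
\sigma_*=\max\{1,\sigma\},\qquad s_p=\sigma_*+\frac{2-\sigma_*}{p},\quad 1\le p\le\infty .
\]
We prove three results.
\begin{itemize}
\item[(I)] Every bounded solution belongs to $W^{2+\ep,1}_{\rm loc}$ for some $\ep>0$, however small the order $\sigma$ is.
\item[(II)] For every $d\ge1$, $p\in[1,\infty]$ and $s>s_p$, there is an equation with $f_u=0$ and a bounded solution which belongs to $W^{s,p}(B)$ for no ball $B\subset B_1$.
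\item[(III)] For $\gamma>\sigma>1$ and a suitable $d$, there is an equation with $f_u=0$ and \emph{homogeneous} smooth kernels which has a bounded solution outside $C^\gamma_{\rm loc}$.
\end{itemize}
Together with the known H\"older estimates, (I) and (II) give, for $f_u=0$:
\begin{equation}\label{iff}
\text{\it all bounded solutions of all equations \eqref{hjb} lie in }W^{s,p}_{\rm loc}\quad\Longleftrightarrow\quad s\le s_p .
\end{equation}
Here $W^{s,p}$ is the Sobolev-Slobodeckij space, a H\"older or Lipschitz space if $p=\infty$, and $C^\gamma=C^{1,\gamma-1}$ for $1<\gamma<2$.

The known second order information on HJB equations with jumps is one-sided. Jing \cite{J}, building on Buckdahn, Cannarsa and Quincampoix \cite{BCQ} and on Buckdahn, Huang and Li \cite{BHL}, proved semiconcavity in time and space for possibly degenerate equations with a finite L\'evy measure. Mou \cite{M} treated stationary equations in the whole space. Interior semiconcavity for uniformly elliptic equations was proved by Cabr\'e, Dipierro and Valdinoci \cite{CDV} for affine images of the fractional Laplacian, and by Ros-Oton, Torres-Latorre and Weidner \cite{RTW} for general smooth kernels. Semiconcavity says that $D^2V$ is a measure, and Alexandrov's theorem then gives a second order expansion almost everywhere. It does not exclude a singular part of $D^2V$. For \eqref{hjb} this is done by (I), while (II) shows that no integrability exponent $p>1$ for $D^2V$ is valid for all equations. The picture resembles that for the Monge-Amp\`ere equation with bounded density \cite{DFS,W}.

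Two-sided estimates go back to Caffarelli and Silvestre \cite{CS1,CS2}, who proved $V\in C^{\sigma_*+\alpha}_{\rm loc}$ for a small $\alpha>0$; see also \cite{JX,S}, and \cite{K,Y} for Sobolev estimates of order $\sigma$. The authors of \cite{RTW} state as an open problem whether solutions are more regular than this when the kernels are smooth, and ask whether they are $C^{1,1}$, at least for $\sigma\ge1$. The equivalence \eqref{iff} settles both questions, and (III) shows that for $\sigma>1$ the H\"older exponent does not improve for stable operators. For second order Bellman equations, Fern\'andez-Real \cite{F} recently showed that the exponent in the $C^{2,\alpha}$ estimate can be arbitrarily small. His construction, by homogeneous solutions of a transmission problem, is different from ours. Our examples use infinitely many controls.

The proof of (I) applies to second differences of $V$ the touching argument behind the nonlocal $L^1$ weak Harnack inequality (see \cite{RS}), and then Widman's hole-filling device \cite{Wi}. For (II) and (III) we follow the principle of Nadirashvili and Vl\u{a}du\c{t} \cite{NV} of choosing the function first and the equation afterwards. A function $v=-V$ solves some equation \eqref{hjb} as soon as every point $x_0$ has an admissible kernel $K$ for which $L_Kv$ attains the maximal value $0$ at $x_0$. For (II) we assemble $K$ scale by scale. A homogeneous kernel cannot be adjusted in this way. For (III) we therefore use an anisotropic self-similar function, for which a choice of jump directions amounts to a choice of scales.

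Sections 2, 3 and 4 contain (I), (II) and (III), respectively. Section 3 also gives an example with a terminal condition. Three computational lemmas are proved in the Appendix.

\section{Sobolev Regularity}

We make the following assumptions, with $0<\lambda\le\Lambda$ independent of $u\in U$.

\medskip
\noindent\textbf{(H1)} $K_u$ is even, $K_u(z)\ge\lambda|z|^{-d-\sigma}$, and $|D^jK_u(z)|\le\Lambda|z|^{-d-\sigma-j}$ for $j=0,1,2$.

\noindent\textbf{(H2)} $\sup_u\|f_u\|_{C^2(B_1)}<\infty$.
\medskip

By a solution we mean a viscosity solution which is bounded and continuous on $\R^d$. Under these assumptions it belongs to $C^{\sigma+\alpha}_{\rm loc}(B_1)$ for some $\alpha>0$, so that \eqref{hjb} holds pointwise \cite[Theorem 1.3]{S}. If $f_u=0$, it also belongs to $C^{1+\alpha}_{\rm loc}(B_1)$ \cite{CS1}. Conversely, a bounded continuous function of class $C^{\sigma+\alpha}_{\rm loc}(B_1)$ which satisfies \eqref{hjb} pointwise is a solution.

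\begin{theorem}\label{thm:sob}
Assume {\bf(H1)} and {\bf(H2)}. There are $\ep,C>0$, depending only on $d,\sigma,\lambda,\Lambda$, such that every solution of \eqref{hjb} satisfies
\[
\|V\|_{W^{2+\ep,1}(B_{1/2})}\le C\Big(\|V\|_{L^\infty(\R^d)}+\sup_u\|f_u\|_{C^2(B_1)}\Big).
\]
\end{theorem}

\begin{remark}
The implication ``$\Leftarrow$'' in \eqref{iff} follows. For $p=1$ it is contained in the theorem, after scaling and covering. For $p>1$, interpolation of the local bounds $\|\delta_zV\|_{L^1}\le C|z|^2$ and $\|\delta_zV\|_{L^\infty}\le C|z|^{\sigma_*+\alpha}$ gives $\|\delta_zV\|_{L^p}\le C|z|^{s_p+\alpha(1-1/p)}$. Thus, for every $p$, each solution lies in $W^{s,p}_{\rm loc}$ for some $s>s_p$ which depends on the equation.
\end{remark}

We normalize the bracket in the theorem to be at most $1$. Put $v=-V$ and $w=|h|^{-2}\delta_hv$, where $0<|h|\le1/16$. Constants will not depend on $h$. Fix a smooth radial function $\zeta$ with $1_{B_{1/2}}\le\zeta\le1_{B_1}$ and write $K^r=\zeta(\cdot/r)K$. The first lemma contains the semiconcavity estimate of \cite{RTW}. We give a direct proof, since we also need \eqref{trunc}.

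\begin{lemma}\label{lem:semi}
For every $x\in B_{7/8}$ there is $u\in U$ such that, for $0<r<1$,
\begin{equation}\label{trunc}
L_{K_u^r}w(x)\le2\mu_rw(x)+Cr^{-\sigma-2},\qquad\text{where } cr^{-\sigma}\le\mu_r\le Cr^{-\sigma}.
\end{equation}
Moreover, $w\ge-C$ in $B_{13/16}$.
\end{lemma}

\begin{proof}
Choose $u$ with $L_{K_u}v(x)\ge f_u(x)-|h|^2$. Since $L_{K_u}v\le f_u$ at $x\pm h$, we get $L_{K_u}w(x)\le C$. Let $K'=K_u-K_u^r$ and $\mu_r=\int K'$. Then
\[
L_{K'}w(x)=2|h|^{-2}\int v(x+z)\,\delta_hK'(z)\,\d z-2\mu_rw(x),
\]
and $\|D^2K'\|_{L^1}\le Cr^{-\sigma-2}$. This proves \eqref{trunc}.

Let $\vartheta(x)=(7/8)^2-|x|^2$, and suppose that $-\vartheta^2w$ has a positive maximum $M$ over $B_{7/8}$, attained at $x$. Take $r=\theta\vartheta(x)$ with $\theta\le1/4$. For $|z|\le r$ we have
\[
\delta_zw(x)\ge-M\delta_z(\vartheta^{-2})(x)\ge-CM|z|^2\vartheta(x)^{-4}.
\]
Multiplying \eqref{trunc} by $r^\sigma\vartheta(x)^2$ gives $-CM\theta^2\le-cM+C\theta^{-2}$. For a fixed small $\theta$ this yields $M\le C$.
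\end{proof}

Let $W=w+C$, with $C>0$ such that $W\ge1$ in $B_{13/16}$. Integrating against a smooth cutoff and moving $\delta_h$ onto the cutoff, we get $\int_{B_{3/4}}W\le C$. For $x\in B_{5/8}$ and $k\ge0$, put
\[
\rho_k=2^{-k}/16,\qquad m_k(x)=\min_{|y-x|\le\rho_k}W(y).
\]

\begin{lemma}\label{lem:avg}
For $x\in B_{5/8}$ and $k\ge5$,
\[
\frac1{|B_{\rho_k}|}\int_{B_{\rho_k}(x)}W-m_k(x)\le C\sum_{j=1}^k2^{-j\sigma}\big(m_k(x)-m_{k-j}(x)\big)+C\rho_k^\sigma W(x).
\]
\end{lemma}

\begin{proof}
Write $\rho=\rho_k$ and $m_i=m_i(x)$, and take $t>m_k-m_{k-2}$. Let $y_0$ minimize $\widetilde W(y)=W(y)+t|y-x|^2/\rho^2$ over $|y-x|\le4\rho$. Then $\widetilde W(y_0)\le m_k+t<m_{k-2}+2t$, so $|y_0-x|<\sqrt2\rho$. By \eqref{trunc} with $r=1/64$, for some $u$,
\[
L_{K_u^r}W(y_0)\le CW(y_0)\le C(W(x)+t).
\]
We bound the left-hand side from below. The ball $B_{5\rho/2}(y_0)$ contains $B_\rho(x)$ and is contained in $B_{4\rho}(x)$, and $K_u^r=K_u$ on $B_{5\rho/2}$. Hence the jumps $|z|\le5\rho/2$ contribute at least
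\[
c\rho^{-d-\sigma}\int_{B_\rho(x)}\big(\widetilde W-\widetilde W(y_0)\big)-Ct\rho^{-\sigma}
\ge c\rho^{-d-\sigma}\int_{B_\rho(x)}(W-m_k)-Ct\rho^{-\sigma}.
\]
If $5\rho/2<|z|\le r$ and $2^{j-1}\rho<2|z|\le2^j\rho$, then $j\le k$ and $\delta_zW(y_0)\ge-2(m_k+t-m_{k-j})$. These jumps contribute at least $-C\rho^{-\sigma}\sum_{j=1}^k2^{-j\sigma}(m_k+t-m_{k-j})$. We conclude by letting $t\downarrow m_k-m_{k-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sob}]
Take a smooth $\chi$ with $1_{B_{9/16}}\le\chi\le1_{B_{5/8}}$, and let $e_k=\int\chi(W-m_k)$, so that $0\le e_k\le C$. Integrate Lemma \ref{lem:avg} against $\chi$. Replacing the average of $W$ by $W$ costs at most $C\rho_k$. With $\sigma'=\min\{\sigma,1\}$ we obtain
\[
e_k\le C_1\sum_{j=1}^k2^{-j\sigma}(e_{k-j}-e_k)+C_12^{-k\sigma'},\qquad k\ge5.
\]
Choose $\ep\in(0,\sigma')$ with $C_1\sum_{j\ge1}2^{-j\sigma}(2^{j\ep}-1)\le1/2$, and $M\ge2C_1$ with $e_k\le M2^{-k\ep}$ for $k\le4$. This bound persists for all $k$: at the first index where it failed, the last display would give $e_k\le(M/2+C_1)2^{-k\ep}$.

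For $|y|\le\rho_k$ and $x\in B_{1/2}$ we have
\[
|W(x+y)-W(x)|\le(W-m_k)(x)+(W-m_k)(x+y).
\]
Therefore $\|w(\cdot+y)-w\|_{L^1(B_{1/2})}\le C|y|^\ep$ for $|y|\le1/16$. So $w$ is bounded, uniformly in $h$, in $W^{\ep/2,1}(B_{1/2})$, which is compactly embedded in $L^1(B_{1/2})$. Letting $h\to0$ along a unit vector $e$, we obtain the same bound for $\partial_{ee}v$. Mixed derivatives follow by polarization.
\end{proof}

\section{Optimality}

The kernels of our examples satisfy {\bf(H1)} and, with constants $\Lambda_j$ independent of $u$,

\medskip
\noindent\textbf{(H3)} $|D^jK_u(z)|\le\Lambda_j|z|^{-d-\sigma-j}$ for all $j\ge0$.

\begin{theorem}\label{thm:opt}
Let $d\ge1$, $\sigma\in(0,2)$, $p\in[1,\infty]$ and $s>s_p$. There are kernels satisfying {\bf(H1)} and {\bf(H3)}, and a solution $V$ of \eqref{hjb} with $f_u=0$, such that $V\notin W^{s,p}(B)$ for every ball $B\subset B_1$.
\end{theorem}

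\begin{remark}
Thus a solution can be nowhere $C^\gamma$, for any given $\gamma>\sigma_*$, and its Hessian can be nowhere in $L^p$, for any given $p>1$. In particular, there need not be any open set on which the regularity improves.
\end{remark}

By Sobolev's embedding, the case $p=1$ follows from the case $s=2$, $p>1$. So we assume $p>1$ and $s_p<s\le2$. We work in dimension one until the last step. Fix $\gamma$ and $\ep>0$ with
\[
\sigma_*<\gamma<\min\{2,1+\sigma\},\qquad\gamma+\frac{2-\gamma}p+\ep<s,
\]
and put $\alpha=\gamma-\sigma\in(0,1)$ and $k_*(z)=|z|^{-1-\sigma}$.

For $h:\R\to\R$, let $[h]_{x_0}$ be the least $C\in[0,\infty]$ such that, for some $|\xi|\le C$,
\[
h(x)\le h(x_0)+\xi(x-x_0)+C(x-x_0)^2\quad\text{for all }x\in\R.
\]
This quantity is positively homogeneous and countably subadditive in $h$, and
\begin{equation}\label{loc}
[h]_{x_0}\le C_\rho\big(\|h\|_{L^\infty(\R)}+\|h\|_{C^2(x_0-\rho,x_0+\rho)}\big).
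\end{equation}

Let $a=1/200$, $\theta=a/40$ and $J=[-a/8,a/8]$. Let $\omega=\omega_0+\omega_++\omega_-$ be a sum of smooth functions with values in $[0,1]$, where
\begin{itemize}
\item $\omega_0$ is even, equals $1$ on $[-1,1]$ and is supported in $[-2,2]$;
\item $\omega_+$ is supported in $[9,11]$ and has integral $a$;
\item $\omega_-$ is supported in $[-41,-39]$ and has integral $2a$.
\end{itemize}
For small $r>0$ put $n=\lfloor\theta r^{1-\gamma}\rfloor$ and $S_i(x)=c_i+rx$, where $c_1,\dots,c_n$ are equally spaced from $-a/32$ to $a/32$. Since $\gamma<2$, we can fix $r$ so small that the intervals $S_i([-200,200])$ are disjoint and lie in $[-a/16,a/16]$, and that $nr\ge r^{2-\gamma+\ep}$. From now on constants may depend on $r$. For a word $I=i_1\cdots i_j$ write $S_I=S_{i_1}\circ\dots\circ S_{i_j}$, and set
\[
w=\sum_{j\ge0}r^{j(\gamma-2)}\sum_{|I|=j}\omega\circ S_I^{-1},\qquad E=\bigcap_{j\ge0}\bigcup_{|I|=j}S_I(J).
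\]
The set $E\subset[-a/16,a/16]$ is compact and null. The function $w-\omega\ge0$ is supported in $[-a/16,a/16]$, and its integral is at most $5\theta/(1-\theta)\le a/4$. Let $\psi''=w$, and let $v_0$ be the product of $\psi$ with a smooth cutoff which equals $1$ on $[-60,60]$ and is supported in $[-100,100]$.

\begin{lemma}\label{lem:reg}
We have $v_0\in C^\gamma(\R)\cap C^\infty(\R\setminus E)$ and $v_0''\ge-C$. If $k$ is even and $0\le k\le k_*$, then $h=L_kv_0$ satisfies $\|h\|_{C^\alpha(\R)}\le C$, is $C^2$ outside $E$, and
\[
|h^{(j)}(x)|\le C\min\{\dist(x,E),1\}^{\alpha-j},\qquad j=1,2.
\]
\end{lemma}

The proof is in the Appendix. Next, let $\varrho_1$ and $\varrho_0$ be smooth even probability densities supported in $\{20\le|z|\le21\}$ and $\{50\le|z|\le51\}$, respectively. For $t\in[0,1]$ put
\[
\varrho_t=t\varrho_1+(1-t)\varrho_0,\qquad k_{j,t}(z)=r^{-j(1+\sigma)}\varrho_t(z/r^j),\qquad h_{j,t}=L_{k_{j,t}}\psi .
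\]
The bumps $\omega_\pm$ allow us to move the maximum of $h_{j,t}$ by changing $t$.

\begin{lemma}\label{lem:one}
Let $|I|=j$, $x_0\in S_I(J)$ and $|\xi|\le a/2$. There is $t\in[0,1]$ such that
\[
r^{-j\alpha}\big(h_{j,t}(x_0+r^jy)-h_{j,t}(x_0)\big)\le
\begin{cases}\xi y-y^2,&|y|\le1/2,\\ \xi^2,&y\in\R.\end{cases}
\]
\end{lemma}

\begin{proof}
We use $\delta_z\psi(x)=\int(|z|-|x-y|)_+w(y)\,\d y$. First let $j=0$ and $h=h_{0,t}$. For $|x|\le5$, the interval $[x-|z|,x+|z|]$ contains the supports of $\omega_0$ and $\omega_+$. It contains that of $\omega_-$ if $|z|\ge50$, and misses it if $|z|\le21$. Hence
\[
h'(x)=\int_x^5w-\int_{-5}^xw+(2t-1)a,\qquad h''(x)=-2w(x)\qquad(|x|\le5).
\]
At $x_0$ the difference of the two integrals has modulus at most $2|x_0|+a/4\le a/2$, so we can choose $t$ with $h'(x_0)=\xi$. Since $w\ge1$ on $[-1,1]$, we have $h(x)-h(x_0)\le\xi(x-x_0)-(x-x_0)^2$ there. The right-hand side is negative at $x=\pm1$, so concavity gives $h(x)\le h(x_0)$ for $1\le|x|\le5$. For $|x|\ge5$, with $M=\int_{-2}^2w\ge2$,
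\[
\delta_z\psi(x)-\delta_z\psi(x_0)\le(|z|-3)M+153a-(|z|-2-a/8)M<0.
\]
This settles $j=0$.

In general let $b_j=\sum_{i<j}r^{i(\gamma-2)}$. Since $\omega=1$ on $[-1,1]$, we have $w(S_{I'}y)=r^{j(\gamma-2)}w(y)+b_j$ for $|I'|=j$ and $|y|\le200$, while $w\le b_j$ outside the intervals $S_{I'}([-41,41])$. So there is a constant $C_{j,t}$, the same for all $I'$, with
\[
h_{j,t}(S_{I'}y)=r^{j\alpha}h_{0,t}(y)+C_{j,t}\qquad(|y|\le100),
\]
and $h_{j,t}\le C_{j,t}$ outside the intervals $S_{I'}([-100,100])$. As $h_{0,t}\ge0$, the claim follows from the case $j=0$.
\end{proof}

\begin{lemma}\label{lem:cantor}
There is $\eta>0$ such that for every $x_0\notin E$ there is a smooth even kernel $k_{x_0}\ge0$ with
\[
[L_{\eta k_*+k_{x_0}}v_0]_{x_0}\le C,\qquad|D^jk_{x_0}(z)|\le C_j|z|^{-1-\sigma-j}\quad(j\ge0).
\]
It is supported in $\{\dist(x_0,E)\le|z|\le51\}$, and it vanishes if $|x_0|>a/10$.
\end{lemma}

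\begin{proof}
For $|x_0|>a/10$ use Lemma \ref{lem:reg} and \eqref{loc}. Otherwise let $l$ be the largest integer such that $x_0\in S_I(J)$ for some $|I|=l$. Then $ar^{l+1}/16\le\dist(x_0,E)\le r^l$. Let $h=L_{k_*}v_0$. By Lemma \ref{lem:reg}, $\xi=-\eta r^{l(1-\alpha)}h'(x_0)$ satisfies $|\xi|\le C\eta$, and
\[
|h(x)-h(x_0)-h'(x_0)(x-x_0)|\le Cr^{l(\alpha-2)}|x-x_0|^2\quad\text{if }|x-x_0|\le r^l.
\]
For small $\eta$, apply Lemma \ref{lem:one} with this $\xi$ at level $l$, and with slope $0$ at the levels $j<l$. This gives $t_0,\dots,t_l$. Put $k_{x_0}=\sum_{j\le l}k_{j,t_j}$ and $H=L_{\eta k_*+k_{x_0}}v_0$. On $J$ we have $H=\eta h+\sum_{j\le l}h_{j,t_j}$, and each term with $j<l$ is maximal at $x_0$.

Let $x\in J$. If $|x-x_0|\le r^l/2$, the linear terms cancel and
\[
H(x)-H(x_0)\le(C\eta-1)r^{l(\alpha-2)}|x-x_0|^2.
\]
Otherwise $r^{j+1}/2<|x-x_0|\le r^j/2$ for some $0\le j<l$, and
\[
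H(x)-H(x_0)\le r^{j\alpha}(-r^2/4+\xi^2+C\eta).
\]
So for small $\eta$, independent of $x_0$, the function $H$ is maximal over $J$ at $x_0$. Since $H$ is uniformly bounded and $\dist(x_0,\partial J)\ge a/40$, we get $[H]_{x_0}\le C$.
\end{proof}

We now superpose copies of $v_0$. The ellipticity does not deteriorate, because different copies use jumps of different sizes.

\begin{lemma}\label{lem:dense}
There is $v\in C^\gamma(\R)$, supported in $[-2,2]$, which is in $W^{s,p}$ on no subinterval of $(-1,1)$ and has the following property. For almost every $x_0\in\R$ there is a kernel $K_{x_0}$ such that
\[
[L_{K_{x_0}}v]_{x_0}\le3,\qquad[-v]_{x_0}\le1.
\]
These kernels satisfy {\bf(H1)} and {\bf(H3)} uniformly, and equal $\eta k_*$ for $|z|\ge1$.
\end{lemma}

\begin{proof}
We choose $x_l,\rho_l,A_l$ inductively, in this order, for $l\ge1$, and put
\[
v_l(x)=A_lv_0\Big(\frac{x-x_l}{\rho_l}\Big),\quad E_l=x_l+\rho_lE,\quad k^l(z)=\rho_l^{-1-\sigma}k_{(x_0-x_l)/\rho_l}(z/\rho_l).
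\]
Here $x_0$ is any point outside the sets $E_l$, and all choices are uniform in $x_0$. Take $x_l$ in the $l$-th rational subinterval of $(-1,1)$ and outside $E_1\cup\dots\cup E_{l-1}$. Let $e_l\in(0,1]$ be at most its distance from this union, and require $\rho_l\le e_l/200$. If $k^l\ne0$, then $|x_0-x_l|\le\rho_l$, so $\dist(x_0,E_i)>51\rho_l$ for $i<l$. Thus the $k^l$ have disjoint supports, and $K_{x_0}=\eta k_*+\sum_lk^l$ satisfies {\bf(H1)} and {\bf(H3)} uniformly.

The function $L_{k^l}\sum_{i<l}v_i$ is $O(\rho_l^\alpha)$ in $L^\infty$, and $O(\rho_l^{2-\sigma})$ in $C^2$ within distance $e_l/8$ of $x_0$. By \eqref{loc} we can fix $\rho_l$ so that
\[
\Big[L_{k^l}\sum_{i<l}v_i\Big]_{x_0}\le2^{-l}.
\]
Next let $k=\sum_{i<l}k^i$. We claim that $[L_kv_l]_{x_0}\le C_lA_l$. If $|x_0-x_l|\ge e_l/2$, this follows from Lemma \ref{lem:reg} and \eqref{loc}. Otherwise $k$ is supported in $\{e_l/2\le|z|\le1\}$, so $L_kv_l=2k*v_l-2\|k\|_{L^1}v_l$. The claim then follows from the smoothness of $k$ and the semiconvexity of $v_0$. With Lemma \ref{lem:cantor}, we can therefore fix $A_l>0$ so that each of
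\[
[L_kv_l]_{x_0},\quad[L_{\eta k_*+k^l}v_l]_{x_0},\quad\sup_x[-v_l]_x,\quad\|v_l\|_{C^\gamma}
\]
is at most $2^{-l}$. Summation gives the two bounds for $v=\sum_{l\ge1}v_l$.

Finally, for $z=r^j/2$ we have $\delta_zv_0\ge r^{j\gamma}/4$ on $\bigcup_{|I|=j}S_I([-1/2,1/2])$, a set of measure $(nr)^j\ge r^{j(2-\gamma+\ep)}$. Since $\delta_zv\ge\delta_zv_l-2z^2$, it follows that
\[
\|\delta_zv\|_{L^p(x_l-\rho_l,x_l+\rho_l)}\ge c_l|z|^{\gamma+(2-\gamma)/p+\ep}
\]
along a sequence $z\to0$. For a function in $W^{s,p}$ near this interval, the left-hand side would be $O(|z|^s)$. We may assume $\rho_l\to0$, and then every subinterval of $(-1,1)$ compactly contains one of these intervals.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:opt}]
We remove the touching parabolas by means of exterior data. Let $P_1,\dots,P_6$ be the polynomials $\pm1,\pm x,\pm x^2$, and let $\varrho$ be a smooth even probability density on $[-1,1]$. Choose polynomials $\widetilde P_i$ with $\widetilde P_i*\varrho=P_i$, and a smooth $\chi$ with $1_{[-2,2]}\le\chi\le1_{[-3,3]}$. For $M>0$ and $z_i=z_0+10i$, put
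\[
g(x)=M\sum_{i=1}^6(\chi\widetilde P_i)(x-z_i),\qquad k^{(i)}(z)=\tfrac12\big(\varrho(z-z_i)+\varrho(z+z_i)\big).
\]
Given $M$, take $z_0>0$ so large that $\|L_{\eta k_*}g\|_{C^2([-1,1])}\le1$. On $[-1,1]$ we have
\[
L_{k^{(i)}}(v+g)=MP_i-2v.
\]
By Lemma \ref{lem:dense}, for almost every $x_0\in(-1,1)$ the function $L_{K_{x_0}}(v+g)-2v$ is touched from above at $x_0$, on $[-1,1]$, by a quadratic polynomial $P$. The sum of the moduli of its coefficients is bounded independently of $x_0$ and $M$. Take $M$ equal to this bound. Then $-P$ is a convex combination of the $MP_i$. Adding the same combination of the $k^{(i)}$ to $K_{x_0}$, we obtain a kernel $K$ with
\[
L_K(v+g)\le0\ \text{ on }[-1,1],\qquad L_K(v+g)(x_0)=0.
\]
These kernels satisfy {\bf(H1)} and {\bf(H3)} uniformly. The functions $L_K(v+g)$ are bounded in $C^\alpha$ by \eqref{holder} below, so their supremum vanishes on all of $[-1,1]$. Hence $V=-(v+g)$ proves the theorem for $d=1$.

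For $d>1$ we use the same function of the first coordinate, and replace each kernel by one on $\R\times\R^{d-1}$ with the same marginal. Namely, $k_*$ is replaced by a multiple of $|z|^{-d-\sigma}$, and each bump at scale $\ell$ is multiplied by $\ell^{1-d}\varrho'(z'/\ell)$, where $\varrho'$ is a smooth even probability density on the unit ball of $\R^{d-1}$. This preserves {\bf(H1)} and {\bf(H3)}.
\end{proof}

The singularities can also arise from smooth data.

\begin{corollary}
Let $d,\sigma,p,s$ be as in Theorem \ref{thm:opt}, and let $T>0$. There are kernels satisfying {\bf(H1)} and {\bf(H3)}, and costs $f_u(t,x)$ with derivatives of every order bounded uniformly in $u$, such that
\[
\partial_tV+\inf_{u\in U}\{L_{K_u}V+f_u\}=0\ \text{ in }[0,T)\times\R^d,\qquad V(T,\cdot)=0,
\]
has a bounded classical solution with $V(t,\cdot)\notin W^{s,p}(B)$ for all $t<T$ and all balls $B\subset B_1$.
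\end{corollary}

\begin{proof}
As before, it suffices to take $d=1$. The controls are the points $x_0$ of Lemma \ref{lem:dense}. The bounded functions $L_{K_{x_0}}v$ and $-v$ are touched from above at $x_0$ by functions $g_{x_0}$ and $\tilde g_{x_0}$ of the form $c_0+(c_1y+c_2y^2)/(1+y^2)$, $y=x-x_0$, with uniformly bounded $c_i$. Take $V=-(T-t)v$ and $f_{x_0}=\tilde g_{x_0}+(T-t)g_{x_0}$. Then $\partial_tV+L_{K_{x_0}}V+f_{x_0}$ is nonnegative and vanishes at $x=x_0$. Equicontinuity gives the equation everywhere.
\end{proof}

\section{Stable Operators}

The examples above rely on kernels which vary from scale to scale. We now forbid this.

\medskip
\noindent\textbf{(H4)} $K_u$ is homogeneous of degree $-d-\sigma$.

\begin{theorem}\label{thm:stable}
Let $1<\sigma<\gamma<2$. There are a dimension $d$, kernels satisfying {\bf(H1)}, {\bf(H3)} and {\bf(H4)}, and a solution of \eqref{hjb} with $f_u=0$ which is not $C^\gamma$ in any neighbourhood of the origin. In particular, it is not $C^{1,1}$.
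\end{theorem}

\begin{remark}
Under {\bf(H4)} we do not determine the optimal exponent for $\sigma\le1$, for a fixed dimension, or for $p<\infty$.
\end{remark}

Fix an integer $b$ with $(\sigma-1)b\ge5$ and an even integer $N=2n\ge1000b$. Put
\[
\begin{gathered}
m=20b+2,\quad d=mN,\quad\kappa=m-\sigma,\quad\theta=16b/N,\quad a=\sigma b-\theta,\\
Q=20\sigma(b-1)-16b,\qquad\alpha=\frac{Q}{20+(N-20)b}.
\end{gathered}
\]
Then $\kappa\ge20b$, $a\ge b+4$ and $4b\le Q\le24b$. We take $N$ so large that $\gamma_0:=\sigma+\alpha<\gamma$. The last parameter is a small $\ep>0$, and we write
\[
\tau=\ep^{1/2},\qquad\nu=\ep^{b-1},\qquad R=\ep^{20+(N-20)b},\qquad q=\ep^Q=R^\alpha .
\]
Until $\ep$ is fixed, constants do not depend on it unless this is indicated.

Split $\R^d$ into orthogonal blocks $Y_i\cong\R^m$, $i\in\Z/N\Z$, and write $X=(X_i)$. The blocks $Y_1,\dots,Y_{20}$ are called \emph{slow} and the others \emph{fast}. We denote by $X'$ the fast components of $X$. Let $\ep_i=\ep$ for slow blocks and $\ep_i=\ep^b$ for fast ones. Define a linear map $A$ by $(AX)_{i-1}=\ep_iX_i$, and write $X^k=A^{-k}X$. Then
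\[
\ep^b|X|\le|AX|\le\ep|X|,\qquad A^N=R\,{\rm Id}.
\]
Define $\beta_k$, $k\in\Z$, by $\beta_0=1$ and $\beta_k/\beta_{k-1}=\ep^a\ep_k^{-\sigma}$. This ratio is $\ep^{a-\sigma}$ for slow $k$ and $\ep^{-\theta}$ for fast $k$, and $\beta_{k+N}=q\beta_k$. Consequently,
\begin{equation}\label{beta}
\begin{gathered}
\ep^{2b}\le\beta_1\le\ep^{b+2},\qquad\sum_{k\ge2}\beta_k\le C(\beta_1^2+q),\qquad\beta_k\le1\quad(k\ge20-N),\\
\beta_{-j}=\ep^{\theta j}\quad(0\le j\le N-20),\qquad\beta_{-j}\le q^{-1-j/N}\quad(j\ge0).
\end{gathered}
\end{equation}

With $\jb{y}=(1+|y|^2)^{1/2}$, our building block is
\[
F=F_0+\eta g,\qquad F_0(X)=-\nu^{-1}e^{-\nu\jb{X'}}\prod_{i=1}^{20}\jb{X_i}^{-\kappa}.
\]
The function $F_0$ is a smoothed cone in the fast variables, and $g$ will play the role of $\omega_\pm$. For a bounded even function $\ph$ on $S^{m-1}$, put
\[
M^k_\ph f(X)=\int_{Y_k}\delta_zf(X)\,\frac{\ph(z/|z|)}{|z|^{m+\sigma}}\,\d z,\qquad\Psi^k_\ph=M_\ph^kF,\qquad Z_\ph(X)=\beta_1\Psi^1_\ph(X^1).
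\]

\begin{lemma}\label{lem:block}
There are $g\in C_c^\infty(\R^d\setminus\{0\})$, $\eta>0$ and bounded even functions $\ph_0=1,\ph_1,\dots,\ph_d$, all independent of $\ep$, with the following properties. Let $\ph\in\{\ph_0,\dots,\ph_d\}$ and $\ph^t=1+\sum_{j=1}^dt_j\ph_j$, where $|t|\le C_0\tau$ and $\ep$ is small depending on $C_0$.
\begin{itemize}
\item[\rm(a)] $|D^j\Psi^k_\ph(X)|\le C\nu^{-1}(1+|AX|/\ep)^{-\kappa}$ for $j\le2$. If $Y_k$ is fast, then $\|\Psi^k_\ph\|_{C^3}\le C$.
\item[\rm(b)] $D\Psi^0_{\ph_0}(0)=0$, $D\Psi^0_{\ph_j}(0)$ is the $j$-th coordinate vector $e_j$, and for all $k$
\[
\Psi^k_{\ph^t}(X)-\Psi^k_{\ph^t}(0)\le-c\min\{|X|^2,1\}+|t|\min\{|X|,1\}1_{\{k\in N\Z\}}.
\]
\item[\rm(c)] $|DZ_\ph|\le C\ep^2$, and for all $\xi\in\R^d$
\[
D^2Z_{\ph^t}(X)[\xi,\xi]\le C\ep|\xi|^2-c\beta_1|A^{-1}\xi|^2\,1_{\{|X^1|\le1\}}.
\]
\end{itemize}
\end{lemma}

This is proved in the Appendix. Now define
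\[
\Phi(X)=\sum_{k\in\Z}\ep^{ak}\big(F(X^k)-F(0)\big).
\]
Then $\Phi(AX)=\ep^a\Phi(X)$ and $\Phi(RX)=R^{\gamma_0}\Phi(X)$. We have $DF(0)=0$ and $\gamma_0<2$, and the derivatives of $F$ are $O(|X|^{-\kappa})$ at infinity. So the series converges absolutely, with four derivatives, on compact subsets of $\R^d\setminus\{0\}$. By scaling, $|D^j\Phi(X)|\le C_\ep|X|^{\gamma_0-j}$ for $j\le4$, and likewise for the partial sums. In particular
\[
|\delta_z\Phi(X)-\delta_z\Phi(0)|\le C_\ep\min\{|z|^{\gamma_0},|X||z|^{\gamma_0-1}\}.
\]
For a finite even signed measure $\mu$ on $S^{d-1}$ we may therefore define
\[
T_\mu(X)=\int_{S^{d-1}}\int_0^\infty\big(\delta_{r\omega}\Phi(X)-\delta_{r\omega}\Phi(0)\big)\frac{\d r}{r^{1+\sigma}}\,\mu(\d\omega),
\]
and compute it term by term. It satisfies $T_\mu(RX)=qT_\mu(X)$. If $\mu$ has density $\ph$ on the unit sphere of $Y_0$, then $T_\mu$ equals
\[
H_\ph(X)=\sum_{k\in\Z}\beta_k\big(\Psi^k_\ph(X^k)-\Psi^k_\ph(0)\big).
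\]
Let $G_\ph$ be the sum of the terms with $k\le1$. For a suitable positive multiple $\mu$ of the surface measure on the unit sphere of $Y_{-n}$, the function $T_\mu$ equals
\[
\Pi(X)=\frac1{\pi_0}\sum_{k\in\Z}\beta_{k-n}\big(\Psi^{k-n}_{\ph_0}(X^k)-\Psi^{k-n}_{\ph_0}(0)\big),\qquad\pi_0=\sum_{k\ge2}\beta_{k-n}\Psi^{k-n}_{\ph_0}(0).
\]
Letting $|X|\to\infty$ in (a) and (b) gives $\Psi^k_{\ph_0}(0)\ge c$, so the term $k=n$ shows that $\pi_0\ge c$.

The jumps in $Y_0$ will place the maximum of $T_\mu$ at a prescribed point. The jumps in $Y_{-n}$ will lower its value to zero, because $\Pi$ is almost constant there. The following lemma, also proved in the Appendix, makes this precise.

\begin{lemma}\label{lem:sum}
Let $\mathcal D=\{|X|\le1,\ |X^1|\ge\tau/2\}$ and $\ph\in\{\ph_0,\dots,\ph_d\}$.
\begin{itemize}
\item[\rm(a)] Up to an additive constant, $G_\ph-\Psi^0_\ph-Z_\ph$ is $O(\ep)$ in $C^2(B_1)$.
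\item[\rm(b)] Up to an additive constant, $H_\ph-G_\ph$ is $O(\ep^{4b})$ in $C^2(\mathcal D)$. Moreover, $|H_\ph-G_\ph|\le C\ep^3\beta_1$ everywhere.
\item[\rm(c)] $\Pi\le0$ everywhere, and $\Pi+1$ is $O(\ep^{4b})$ both in $C^2(\mathcal D)$ and in $L^\infty(\{q\le|X|\le1\})$.
\end{itemize}
\end{lemma}

Let $\Omega=\{|X|\le\tau\le|X^1|\}$. This set is compact, and its images $A^k\Omega$, $k\in\Z$, cover $\R^d\setminus\{0\}$.

\begin{lemma}\label{lem:key}
There is $\tau_0>0$ such that the following holds for small $\ep$ and all $X_0\in\Omega$. There is a unique $(t,\ell)\in\R^d\times\R$ such that $H=H_{\ph^t}+\ell\Pi$ satisfies $H(X_0)=0$ and $DH(X_0)=0$. Moreover, $|t|\le C_0\tau$, $\ell>0$, and
\[
H(X)\le-c_\ep|X-X_0|^2\quad\text{on }\mathcal A=\{R\tau_0\le|X|\le\tau_0\}.
\]
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:block} and \ref{lem:sum}, the value and gradient at $X_0$ of $H_{\ph_0}$, $H_{\ph_j}$ and $\Pi$ are $(0,0)$, $(0,e_j)$ and $(-1,0)$, respectively, up to errors $O(\tau)$. So the linear system for $(t,\ell)$ has a unique solution, and $|t|+|\ell|\le C_0\tau$.

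Let $G=G_{\ph^t}$. By Lemma \ref{lem:block}(b), $D^2\Psi^0_{\ph_0}(0)\le-c\,{\rm Id}$, and $\Psi^0_\ph$ is bounded in $C^3$. With Lemmas \ref{lem:block}(c) and \ref{lem:sum}(a), we find a fixed $\tau_0\in(0,1)$ such that
\begin{equation}\label{conc}
D^2G(X)[\xi,\xi]\le-c|\xi|^2-c\beta_1|A^{-1}\xi|^2\,1_{\{|X^1|\le1\}}\qquad\text{for }|X|\le\tau_0.
\end{equation}
On $\mathcal D$ we have $H=G+\text{const}+e$, with $e=O(\ep^{4b})$ in $C^2$. In particular $|DG(X_0)|\le C\ep^{4b}$. We distinguish three cases for $X\in\mathcal A$.

\emph{Case 1: $|X^1|\ge\tau/2$.} If $|X-X_0|\le\tau\ep^b/2$, the segment from $X_0$ to $X$ lies in $\mathcal D$, and we apply Taylor's formula to $e$. Otherwise we use the bounds on $e$ and $De$ at the two points. Either way,
\[
|e(X)-e(X_0)-De(X_0)\cdot(X-X_0)|\le C\ep^{2b-1}|X-X_0|^2 .
\]
Hence \eqref{conc} gives $H(X)\le-c|X-X_0|^2$.

\emph{Case 2: $|X^1|\le\tau/2$ and $|X|\ge q$.} Let $\psi(s)=G(X+s(X_0-X))$ and $\rho=|X^1-X_0^1|\ge\tau/2$. By \eqref{conc}, $\psi$ is concave on $[0,1]$, and $\psi''\le-c\beta_1\rho^2$ for $s\le\tau/(2\rho)$. Thus
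\begin{equation}\label{gap}
G(X)-G(X_0)=-\psi'(1)+\int_0^1s\psi''(s)\,\d s\le C\ep^{4b}-c\beta_1\tau^2\le-c'\ep\beta_1.
\end{equation}
At $X$ and at $X_0$ we have $H=G-\ell+O(\ep^3\beta_1)$. Therefore $H(X)\le-c\ep\beta_1$.

The proof of \eqref{gap} also applies to $X=0$. Since $G(0)=0=H(X_0)$, it gives $\ell\ge c\ep\beta_1>0$.

\emph{Case 3: $R\tau_0\le|X|\le q$.} We now know that $\ell\Pi\le0$. Apply Lemma \ref{lem:block}(b) to each term of $H_{\ph^t}$, keeping the negative part only for $k=N$:
\[
H(X)\le-cq\tau_0^2+|t|\sum_{j\in\Z}q^j\min\{R^{-j}|X|,1\}\le-cq\tau_0^2+4C_0\tau q\le-c'q.
\]
The three cases prove the lemma.
\end{proof}

We now fix $\ep$, so small that also $q\le1/6$ and $R^2\le q/6$, and allow constants to depend on it. For an even kernel $K$ satisfying {\bf(H4)}, let $T_K=T_\mu$, where $\mu$ has density $K$ on $S^{d-1}$. Put $\mathcal O(X_0)=\{R^jX_0:j\in\Z\}$.

\begin{lemma}\label{lem:smooth}
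There is a finite-dimensional space $\mathcal K$ of even functions, smooth off the origin and homogeneous of degree $-d-\sigma$, such that for every $X_0\ne0$:
\begin{itemize}
\item[\rm(a)] some $K^0\in\mathcal K$ satisfies $\|K^0\|\le C$, $K^0\ge c$ on $S^{d-1}$, $T_{K^0}(X_0)=0$, and
\[
T_{K^0}(X)\le-c|X|^{\alpha-2}\dist(X,\mathcal O(X_0))^2\quad\text{for all }X\ne0;
\]
\item[\rm(b)] the linear map $K\mapsto(|X_0|^{-\alpha}T_K(X_0),|X_0|^{1-\alpha}DT_K(X_0))$ from $\mathcal K$ to $\R^{1+d}$ has a right inverse of norm at most $C$.
\end{itemize}
\end{lemma}

\begin{proof}
The inner integral in $T_\mu$ depends continuously on $\omega$, with values in $C^2_{\rm loc}(\R^d\setminus\{0\})$. For small $r$ this follows from the $C^4$ bound on $\Phi$. For the remaining $r$, the integrand and its first two derivatives in $X$ are bounded by
\[
Cr^{-1-\sigma}\big(r^{\gamma_0-1}+|r-|X||^{\gamma_0-2}\big),
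\]
and these functions are uniformly integrable because $1<\gamma_0<1+\sigma$.

Apply the heat semigroup of $S^{d-1}$, for a short time, to the $d+2$ measures which define $H_{\ph_0},\dots,H_{\ph_d},\Pi$. They acquire smooth even densities, and the corresponding functions change arbitrarily little in $C^2$ near $\mathcal A$. For $X_0\in\Omega$ the linear system of Lemma \ref{lem:key} stays invertible, and its solution changes little, uniformly in $X_0$. So the new solution still satisfies $\ph^t\ge1/2$ and $\ell>0$. As the heat kernel is positive, the resulting density is bounded below. The change in $H$ is small in $C^2$ and vanishes at $X_0$ together with its gradient, so the bound $-c|X-X_0|^2$ on $\mathcal A$ survives. Scaling by powers of $R$ gives (a) for $X_0\in\Omega$, and the invertibility of the system gives (b).

For other $X_0$ we transport these kernels. If $K^{(k)}(z)=|\det A|^{-k}K(A^{-k}z)$, then $T_{K^{(k)}}(A^kX)=\ep^{ak}T_K(X)$. Only $0\le k<N$ is needed, since $A^N=R\,{\rm Id}$ and $T_K(RX)=R^\alpha T_K(X)$. Let $\mathcal K$ be the span of all these kernels.
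\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
It remains to replace $\Phi$ by a bounded function without creating running costs. Let $v=\chi\Phi+v_1$, where $\chi$ is smooth with $1_{B_2}\le\chi\le1_{B_3}$, and $v_1$ is continuous and supported in $\{3\le|y|\le4\}$. For a smooth even homogeneous kernel $K$, $X\in B_1$ and $\widetilde\Phi=(1-\chi)\Phi$,
\[
\begin{aligned}
L_Kv(X)-T_K(X)={}&L_K(\chi\Phi)(0)-2\int\big(\widetilde\Phi(X+z)-\widetilde\Phi(z)\big)K(z)\,\d z\\
&+2\int v_1(y)K(y-X)\,\d y.
\end{aligned}
\]
This function is $C^3$. After integration by parts, its $j$-th derivative at $0$, for $j\le2$, takes the form $\int_{S^{d-1}}m_jD^jK$, with continuous functions $m_j$ independent of $K$. The contribution of $v_1$ to $m_j(\omega)$ is $2(-1)^j\int_3^4v_1(r\omega)r^{-1-\sigma-j}\d r$. The three weights are linearly independent, so we can prescribe $m_0,m_1,m_2$ by choosing $v_1$.

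We take $m_1=0$ and $m_2=-2$. For $m_0$ we take a smooth even function of norm one in $L^2(S^{d-1})$ which is orthogonal to $\mathcal K$, and we let $K_*$ be its extension of degree $-d-\sigma$. For $K\in\mathcal K+\R K_*$ we obtain
\[
L_Kv(X)=T_K(X)+\int_{S^{d-1}}KK_*-P_K(X)+O(\|K\||X|^3),
\]
where
\[
P_K(X)=\int_{S^{d-1}}D^2K[X,X]=\int_{S^{d-1}}K\,D^2(|\cdot|^{2+\sigma})[X,X].
\]
The last identity holds because a derivative of a function homogeneous of degree $1-d$ has mean zero on the sphere. We apply this to $|y|^{2+\sigma}\partial_XK-K\partial_X|y|^{2+\sigma}$.

Let $\rho=|X_0|>0$ be small, let $K^0$ be given by Lemma \ref{lem:smooth}(a), and write $P=P_{K^0}$. Then $c|X|^2\le P(X)\le C|X|^2$. We look for
\[
K=K^0+K',\qquad K'\in\mathcal K-P(X_0)K_*,
\]
such that $L_Kv$ and its gradient vanish at $X_0$. In the normalization of Lemma \ref{lem:smooth}(b), this is a linear system with right-hand side $O(\rho^{2-\alpha})$, whose operator differs by $O(\rho^{2-\alpha})$ from the one in that lemma. So it has a solution with $\|K'\|\le C\rho^{2-\alpha}$. For small $\rho$, the kernels $K$ satisfy {\bf(H1)}, {\bf(H3)} and {\bf(H4)} uniformly.

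We claim that $L_Kv\le0$ in a fixed small ball $B_{\rho_1}$. If $\rho_1$ and $\rho$ are small, then in this ball
\[
\Delta(X):=L_Kv(X)-T_{K^0}(X)=T_{K'}(X)-P(X_0)-P(X)+e(X),\qquad|e|\le P/2.
\]
Since $|T_{K'}(X)|\le C\rho^{2-\alpha}|X|^\alpha$, we have $\Delta<0$ outside an annulus $\rho/C_1\le|X|\le C_1\rho$. The larger annulus $\rho/(2C_1)\le|X|\le2C_1\rho$ lies in $B_{\rho_1}$ for small $\rho$, and on it $|D^j\Delta|\le C\rho^{2-j}$ for $j\le2$. Both $\Delta$ and $D\Delta$ vanish at $X_0$. In particular $T_{K'}(X_0)\le3P(X_0)$, so at the other points of $\mathcal O(X_0)\cap B_{\rho_1}$,
\[
\Delta(R^jX_0)\le\big(3q^j-1-R^{2j}/2\big)P(X_0)\le-P(X_0)/2\qquad(j\ne0).
\]
It follows that $\Delta(X)\le C\dist(X,\mathcal O(X_0))^2$ on the smaller annulus. There we also have $T_{K^0}(X)\le-c\rho^{\alpha-2}\dist(X,\mathcal O(X_0))^2$. Since $T_{K^0}\le0$ everywhere, the claim holds for all $\rho$ below some $\rho_2\in(0,\rho_1)$.

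The supremum of $L_Kv$ over these kernels thus vanishes in $B_{\rho_2}\setminus\{0\}$, and by equicontinuity also at $0$. Hence $V(x)=-v(\rho_2x)$ solves \eqref{hjb} with $f_u=0$. If $V$ were $C^\gamma$ near $0$, then $\Phi(X)=O(|X|^\gamma)$, because $\Phi$ and $D\Phi$ vanish at $0$. Since $\Phi(RX)=R^{\gamma_0}\Phi(X)$ and $\gamma_0<\gamma$, this would force $\Phi\equiv0$, contrary to Lemma \ref{lem:key}.
\end{proof}

\section{Appendix}

It remains to prove Lemmas \ref{lem:reg}, \ref{lem:block} and \ref{lem:sum}.

\begin{proof}[Proof of Lemma \ref{lem:reg}]
The terms of $w$ with $|I|=l$ have disjoint supports within distance $42r^l$ of $E$, and their $j$-th derivatives are $O(r^{l(\gamma-2-j)})$. So $v_0$ is smooth outside $E$ and, with $\vartheta=\min\{\dist(x,E),1\}$,
\[
|v_0^{(j)}(x)|\le C\vartheta^{\gamma-j},\qquad j=2,3,4.
\]
Also $v_0''\ge-C$, because $w\ge0$. An interval of length $r^l$ meets at most one set $S_I([-41,41])$ with $|I|=l$, so the integral of $w$ over it is at most $Cr^{l(\gamma-1)}$. Hence $\int_x^{x+\rho}|v_0''|\le C\rho^{\gamma-1}$ for all $x$ and $\rho>0$, and $v_0\in C^\gamma$. Every $f\in C^\gamma(\R)$ satisfies
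\begin{equation}\label{holder}
|\delta_zf|\le C\min\{|z|^\gamma,1\},\qquad|\delta_zf(x)-\delta_zf(y)|\le C\min\{|z|^\gamma,|x-y||z|^{\gamma-1}\}.
\end{equation}
Integration in $z$ gives the $C^\alpha$ bound.

For $x\notin E$ and $j=1,2$, we have $h^{(j)}(x)=L_kv_0^{(j)}(x)$. For $|z|\le\vartheta/2$ we use $|\delta_zv_0^{(j)}(x)|\le Cz^2\vartheta^{\gamma-2-j}$. For $\rho\ge\vartheta/2$, the mean of $|\delta_zv_0^{(j)}(x)|$ over $\rho\le|z|\le2\rho$ is at most $C\rho^{\gamma-j}$. Since $\alpha<1$, summation over dyadic $\rho$ gives the bound $C\vartheta^{\alpha-j}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:block}]
\emph{Choice of $g$ and $\ph_j$.} Take $2d$ small balls in $\R^d$, centred on the unit sphere of $Y_0$, which miss $Y_0^\perp$ and whose traces on $Y_0$ generate disjoint double cones. For $f$ smooth and supported in one of them,
\[
DM^0_{\ph_0}f(0)=2\int_{Y_0}Df(z)|z|^{-m-\sigma}\,\d z.
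\]
This vector can be prescribed arbitrarily. That is clear for the components normal to $Y_0$. For the others we integrate by parts and note that the functions $z_i|z|^{-m-\sigma-2}$ are linearly independent on every open subset of $Y_0$. Let $g$ be the sum of $2d$ such functions, one in each ball, which realize the vectors $\pm e_j$. Let $\ph_j$ be $\eta^{-1}$ times the indicator of the double cone belonging to $+e_j$. Since $F_0$ is even, the two identities in (b) hold. Also $DM^k_\ph g(0)=0$ for $k\notin N\Z$.

For small $\ep$ we have $1/2\le\ph^t\le2$. The two smallness conditions imposed on $\eta$ below use only this bound on $\ph^t$.

\emph{Proof of {\rm(a)}.} Let $\Xi=(\nu X',X_1,\dots,X_{20})$, so that $|\Xi|=|AX|/\ep$. All derivatives of $F$ are $O(\nu^{-1}\jb\Xi^{-\kappa})$. This controls the jumps $|z|\le1$. For the others we use
\begin{equation}\label{conv}
\int_{z\in Y_k,\,|z|\ge1}\jb{\Xi+sz}^{-\kappa}|z|^{-m-\sigma}\,\d z\le C\jb\Xi^{-\kappa},\qquad0<s\le1.
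\end{equation}
To see this, we need only consider the set where $\jb{\Xi+sz}\le\jb\Xi/2$. There $|sz|\ge\jb\Xi/2$, and since $\kappa<m$, this set contributes at most $Cs^\sigma\jb\Xi^{-m-\sigma}\jb\Xi^{m-\kappa}$.

Derivatives of $F$ which involve at least one fast variable are bounded uniformly in $\ep$. So if $Y_k$ is fast, then $|\delta_zD^jF|\le C\min\{|z|,|z|^2\}$ for $z\in Y_k$. As $\sigma>1$, the $C^3$ bound follows.

\emph{Proof of {\rm(b)}.} We have
\[
\begin{gathered}
\nu^{-1}e^{-\nu\jb y}=\frac1{2\sqrt\pi}\int_0^\infty s^{-3/2}e^{-\nu^2/(4s)-s}e^{-s|y|^2}\d s,\\
\jb y^{-\kappa}=\frac1{\Gamma(\kappa/2)}\int_0^\infty s^{\kappa/2-1}e^{-s}e^{-s|y|^2}\d s.
\end{gathered}
\]
The weights are bounded below on $1\le s\le2$, uniformly in $\nu\le1$. Hence $-F_0(X)=\int\cos(X\cdot\xi)\varpi(\xi)\,\d\xi$, with $\varpi\ge c1_{B_1}$. Therefore
\[
M^k_{\ph^t}F_0(X)-M^k_{\ph^t}F_0(0)\le-c\int_{B_1}|\xi_k|^\sigma\big(1-\cos(X\cdot\xi)\big)\,\d\xi\le-c'\min\{|X|^2,1\}.
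\]
The function $\eta M^k_{\ph^t}g$ has $C^2$ norm at most $C\eta$, with $C$ independent of $\eta$, and its gradient at $0$ is $t1_{\{k\in N\Z\}}$. This proves (b) for small $\eta$.

\emph{Proof of {\rm(c)}.} Put $\chi(y)=\jb y^{-\kappa}$ on $\R^m$ and $\chi'=\prod_{i=2}^{20}\chi(X_i)$. Then
\[
\Psi^1_\ph=\nu^{-1}e^{-\nu\jb{X'}}\,(-M^1_\ph\chi)(X_1)\,\chi'+\eta M^1_\ph g.
\]
Its derivatives are $O(1)$ if they involve a fast variable, and $O(\nu^{-1})$ otherwise. On passing to $Z_\ph$, a fast derivative gains a factor $\ep^{-b}$ and a slow one a factor $\ep^{-1}$. Since $\beta_1\le\ep^{b+2}$, we get $|DZ_\ph|\le C\ep^2$, and all second derivatives except the fast-fast block contribute $O(\beta_1\ep^{-b-1})=O(\ep)$. In that block,
\[
D^2\big(\nu^{-1}e^{-\nu\jb{X'}}\big)=-e^{-\nu\jb{X'}}D^2\jb{X'}+O(\nu),\qquad\jb{X'}^{-3}{\rm Id}\le D^2\jb{X'}\le{\rm Id},
\]
and the term $O(\nu)$ again contributes $O(\ep)$.

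We use the classical identity $(-\Delta)^{\sigma/2}\jb y^{-(m-\sigma)}=c_{m,\sigma}\jb y^{-m-\sigma}$ in $\R^m$, where $c_{m,\sigma}>0$ (see \cite{L}). By \eqref{conv}, $|M^1_{\ph_j}\chi|\le C\jb y^{-\kappa}$. Hence
\[
-M^1_{\ph^t}\chi(y)\ge2c\jb y^{-m-\sigma}-C|t|\jb y^{-\kappa}\ge c\jb y^{-m-\sigma}-\ep^{2b}.
\]
Indeed, if $C|t|\jb y^{-\kappa}>c\jb y^{-m-\sigma}$, then $\jb y\ge c'\tau^{-1/(2\sigma)}\ge c'\ep^{-1/8}$, and $\kappa\ge20b$. The error $\ep^{2b}$ contributes $O(\beta_1)$ to $D^2Z_{\ph^t}$.

Finally, $D^2M^1_{\ph^t}g$ is $O(\jb{X_1}^{-m-\sigma})$, and it vanishes unless the other components of $X$ are bounded. For small $\eta$, the term containing $g$ is therefore absorbed by half of the negative term
\[
-c\jb{X_1}^{-m-\sigma}\chi'e^{-\nu\jb{X'}}\jb{X'}^{-3}{\rm Id}.
\]
The other half is at most $-c\,{\rm Id}$ on $B_1$. This proves (c) with the fast part of $A^{-1}\xi$ in place of $A^{-1}\xi$. The slow part can be included, because $\beta_1\ep^{-2}\le\ep$.
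\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sum}]
We use \eqref{beta} and Lemma \ref{lem:block}(a) throughout. For $j\ge N/3$,
\begin{equation}\label{far}
\nu^{-1}\max\{\beta_{-j},\beta_{-j-n}\}\,\ep^j\le\ep^{j-37b-24bj/N}\le\ep^{j/2}.
\end{equation}

(a) The term of index $k=-j\le-1$ has $C^2(B_1)$ norm at most $C\beta_{-j}\ep^j\|\Psi^{-j}_\ph\|_{C^2}$. For $j<N-20$ the block $Y_{-j}$ is fast, and this is at most $C\ep^j$. For the other $j$ we use \eqref{far}.

(b) For $X\in\mathcal D$ and $k\ge2$ we have $|AX^k|/\ep\ge\ep^{3/2-k}/2\ge\ep^{-k/4}/2$. Therefore
\begin{equation}\label{deep}
\|\Psi^i_\ph\circ A^{-k}\|_{C^2(\mathcal D)}\le C\nu^{-1}\ep^{-2bk}\ep^{\kappa k/4}\le C\ep^{3bk-b}\quad\text{for every }i.
\end{equation}
Summation over $k\ge2$ gives the first claim. The second follows from
\[
\nu^{-1}\sum_{k\ge2}\beta_k\le C\ep^{1-b}(\beta_1^2+q)\le C\ep^3\beta_1.
\]

(c) Lemma \ref{lem:block}(b) with $t=0$ gives $\Pi\le0$. Moreover,
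\[
\pi_0(\Pi+1)=\sum_{k\le1}\beta_{k-n}\big(\Psi^{k-n}_{\ph_0}(X^k)-\Psi^{k-n}_{\ph_0}(0)\big)+\sum_{k\ge2}\beta_{k-n}\Psi^{k-n}_{\ph_0}(X^k).
\]
Recall that $\theta n=8b$. In $C^2(B_1)$, the term $k=1$ is at most $C\ep^{\theta(n-1)}\nu^{-1}\ep^{-2b}\le C\ep^{5b}$. A term $k=-j\le0$ is at most $C\nu^{-1}\beta_{-j-n}\ep^j$. This is at most $C\ep^{7b+j}$ if $j+n\le N-20$, and otherwise \eqref{far} applies. So the first sum is $O(\ep^{4b})$ in $C^2(B_1)$.

On $\mathcal D$ the second sum is handled by \eqref{deep}. Now let $|X|\ge q$. For $k\ge2Q$ we have $|AX^k|/\ep\ge\ep^{Q-k}\ge\ep^{-k/2}$, so the $k$-th term is at most $C\ep^{10bk-b}$. For $2\le k<2Q$ it is at most $C\nu^{-1}\ep^{\theta(n-2Q)}\le C\ep^{6b}$, because $2Q\theta\le b$. Since $\pi_0\ge c$, the lemma follows.
\end{proof}

\end{document}
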